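# Distortion of area-preserving surface homeomorphisms and the C⁰ Zimmer problem for non-uniform lattices

Claude

*Autonomous unpublished manuscript*

**Abstract.** We extend the non-distortion theorems of Polterovich and Franks–Handel from area-preserving diffeomorphisms of surfaces to area-preserving homeomorphisms. We deduce that every action of a non-uniform irreducible higher-rank lattice on a compact surface by area-preserving homeomorphisms factors through a finite group. This includes all finite-index subgroups of $\mathrm{SL}_n(\mathbb Z)$, $n\ge3$.

## 1. Introduction

Let $S$ be a closed connected oriented surface with area measure $\mu$. Let $\mathrm{Homeo}_0(S,\mu)$ be the group of area-preserving homeomorphisms isotopic to the identity. An element $f$ of infinite order in a group is *distorted* if its word length satisfies $|f^n|=o(n)$ in some finitely generated subgroup.

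### Previous results

Polterovich [Po] proved that Hamiltonian diffeomorphisms of surfaces of genus at least two are undistorted. He also proved that smooth area-preserving actions of non-uniform higher-rank lattices on surfaces of positive genus are finite. Franks and Handel [FH03, FH06] extended these results to $C^1$ diffeomorphisms and, under additional hypotheses, to the sphere. Cocompact lattices were reached by Brown–Fisher–Hurtado [BFH] and, in class $C^1$, by Brown–Damjanović–Zhang [BDZ]. Most recently, Lee and Miller [LeM] proved finiteness of measure-preserving $C^9$ actions of Kazhdan groups on surfaces. All these results require derivatives.

Much less was known for homeomorphisms. If area is ignored, every infinite-order homeomorphism of the sphere is distorted [CF]. Non-distortion was known for special classes of maps, such as those with linear spreading in the universal cover (see [Mi]) and those detected by $C^0$-continuous quasimorphisms [EPP, BKS, CHMSS, JW]. Rigidity of $\mathrm{SL}_n(\mathbb Z)$ acting by homeomorphisms on spheres was obtained from torsion [BV], which disappears in finite index. The problem on the circle was solved by Deroin and Hurtado [DH]. To my knowledge, it was open whether a torsion-free finite-index subgroup of $\mathrm{SL}_n(\mathbb Z)$, $n\geq 3$, can act faithfully on a compact surface by area-preserving homeomorphisms.

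### New results

**Theorem A.** *Let $f\in\mathrm{Homeo}_0(S,\mu)$, $f\neq \mathrm{id}$. If $S$ is the torus, assume that $f$ has a fixed point. If $S$ is the sphere, assume that $f$ has at least three. Then in every finitely generated subgroup of $\mathrm{Homeo}_0(S,\mu)$ containing $f$ we have $\lim |f^n|/n>0$.*

The fixed-point hypotheses are those of the $C^1$ theorem in [FH06]. In particular, the group of area-preserving homeomorphisms of the disc that fix the boundary pointwise has no distorted elements.

**Theorem B.** *Let $\Gamma$ be a non-uniform irreducible lattice in a connected semisimple linear Lie group of real rank at least two without compact factors. Suppose that $\Gamma$ acts by homeomorphisms on a compact connected surface, preserving a finite non-atomic Borel measure of full support. Then the action factors through a finite group.*

The surface may be non-orientable and may have boundary. Cocompact lattices have no distorted elements and are not covered.

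### The method

Brandenbursky, Kędra and Shelukhin [BKS], following Gambaudo and Ghys [GG], bound a word norm from below by measuring how a map braids points. Their invariants ignore the winding of two strands around each other, and for this reason they are $C^0$-continuous. We use the same principle: *word length is bounded below by braiding, measured in a way that ignores small scales.*

Homogeneous quasimorphisms cannot prove Theorem A, since they vanish on every element conjugate to its inverse. We keep only their Lipschitz property. Also, instead of averaging over points, we thicken the points to discs. An area-preserving map cannot make a disc of given area small, and this fact replaces all derivative estimates (§3). We obtain one linear lower bound from twisting (§4) and one from stretching (§5). We then show that every map in Theorem A is caught by one of these bounds or by linear displacement (§§6–7).

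This division into cases is modelled on [FH06]. The two bounds are inspired by the annular projections and nesting arguments of Masur–Minsky [MM], by fine curve graphs [BHW], and by Jia and Webb's use of curves enclosing definite area [JW]. The dynamical input is the forcing theory of Le Calvez and Tal.

## 2. Conventions and quoted results

Give $S$ a metric of constant curvature with area measure $\mu$. Realize the universal cover $X\subset\widehat{\mathbb C}$ as the sphere, the plane or the unit disc. Put $\Sigma=X$ in the first case, and let $\Sigma=X\cup\{\infty\}$ be the one-point compactification otherwise.

Let $\mathcal G$ be the group of area-preserving homeomorphisms of $X$ that are endpoints of lifts, starting at the identity, of isotopies of $S$. They commute with deck transformations and extend to $\Sigma$. Call $h\in\mathcal G$ **slow** if $|h^n|=o(n)$ in some finitely generated subgroup of $\mathcal G$. Powers of slow elements are slow. Each element of $\mathcal G$ has bounded displacement, so a slow $h$ satisfies
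$$\sup_{x\in X} d(x,h^nx)=o(|n|).\tag{2.1}$$
In particular, if $h^nx=\tau x$ for some $n\geq1$ and some deck transformation $\tau$, then $\tau=1$.

### Transverse trajectories

Let $I$ be an isotopy from the identity to a homeomorphism $F$ of a closed oriented surface $M$. Write $I(x)$ for the path traced by $x$, $\mathrm{Fix}(I)$ for the set of points fixed throughout, and $\mathrm{dom}(I)$ for its complement. The isotopy is *maximal* if no fixed point $x\in\mathrm{dom}(I)$ of $F$ has $I(x)$ contractible in $\mathrm{dom}(I)$.

**(Q1)** Every such isotopy $I$ is homotopic, with fixed endpoints, to a maximal isotopy fixing $\mathrm{Fix}(I)$ [BCL20]. If $I$ is maximal, then $\mathrm{dom}(I)$ carries an oriented foliation such that each $I(x)$ is homotopic in $\mathrm{dom}(I)$, with fixed endpoints, to a *transverse* path, meaning one that crosses leaves from right to left [LC05].

Let $P\cong\mathbb R^2$ be the universal cover of a component $D$ of $\mathrm{dom}(I)$. The isotopy determines a lift $\tilde F$ commuting with the deck group. Each leaf $\phi\subset P$ bounds two closed topological half-planes, $R(\phi)$ on its right and $L(\phi)$ on its left. Transverse paths cannot enter $R(\phi)$ or leave $L(\phi)$, and
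$$\tilde F L(\phi)\subset \operatorname{int}L(\phi),\qquad \tilde F^{-1}R(\phi)\subset\operatorname{int}R(\phi).$$
The *trajectory* of $y\in P$ is a transverse path $\gamma:\mathbb R\to P$ with $\gamma(n)=\tilde F^ny$.

Write $\phi_y$ for the leaf through $y$. An open disc $O\ni y$ is *small* if it is relatively compact, projects injectively to $D$, and satisfies $\tilde F^{-1}O\subset\operatorname{int}R(\phi_y)$ and $\tilde FO\subset\operatorname{int}L(\phi_y)$. The trajectory of any point of $O$ then crosses $\phi_y$ at a time in $(-1,1)$.

Pairwise disjoint closed half-planes have a cyclic order at infinity. Two pairs are *linked* if they alternate in this order. In that case, a path joining the first pair and avoiding the second meets every path joining the second pair and avoiding the first.

A trajectory $\gamma$ **self-crosses** if there are times $t_-<t_+$ and a deck transformation $T$ with the following property. For $R=R(\phi_{\gamma(t_-)})$ and $L=L(\phi_{\gamma(t_+)})$, the half-planes $R,L,TR,TL$ are pairwise disjoint, and $\{R,L\}$ is linked with $\{TR,TL\}$. This is the "transverse self-intersection" of Le Calvez and Tal. Enlarging $[t_-,t_+]$ preserves the property.

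**(Q2)** [LT22, Theorem M] In this situation, suppose that $\gamma(t)=T\gamma(s)$ with $t_-<s<t<t_+$. Then $\tilde F^rz=Tz$ for some $z\in P$ and $r\ge1$.

**(Q3)** [LT18, Proposition 2 and §4] Let $M$ be a sphere, and let $w\in\mathrm{dom}(I)$ be recurrent in both time directions. If a lifted trajectory of $w$ does not self-cross, it meets exactly the same leaves as some lift of a simple transverse loop $\Theta_w$.

### Periodic points

**(Q4)** [LC06] Let $f\in\mathrm{Homeo}_0(S,\mu)$ be nontrivial. Suppose either that $S\ne S^2$ and $\mu$ has rotation vector zero for some isotopy from the identity to $f$, or that $S=S^2$ and $f$ has at least three fixed points. Then $f$ has periodic orbits of arbitrarily large period.

**(Q5)** [BCL06, Theorem 2.1, due to Guillou, Sauzet and Le Calvez] Let $F$ be a homeomorphism of the open annulus, isotopic to the identity and without wandering points. If a lift $\tilde F$ has no fixed point, there is a properly embedded line joining the two ends whose lifts are moved strictly to one side by $\tilde F$.

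Applying (Q5) to lifts of powers gives the Poincaré–Birkhoff property: every rational number between the rotation numbers of two periodic points is the rotation number of a periodic point.

**(Q6)** [BCL06, Proposition 0.2] If moreover $F$ preserves the area of the twice-punctured sphere and has no periodic point, then its rotation set, defined using recurrent points, is a single irrational number.

## 3. Chains of disjoint paths

A *circular arc* is a compact arc in $X$ lying on a round circle of $\widehat{\mathbb C}$. Minimizing geodesic segments are examples. A *$k$-path* is a concatenation of at most $k$ circular arcs.

**Lemma 3.1.** *For every $\delta>0$ there are $k$ and $r>0$ with the following property. If $x_1,\dots,x_4\in X$ have mutual distances at least $\delta$, there are $k$-paths from $x_1$ to $x_2$ and from $x_3$ to $x_4$ at distance at least $r$ from each other.*

*Proof.* On the sphere, every configuration admits two disjoint polygonal paths. Adding short segments handles nearby configurations, and compactness concludes.

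Otherwise, use Cartesian or Fermi coordinates $(u,v)$ with $x_1=(0,0)$ and $x_2=(l,0)$. The metric is $du^2+dv^2$ or $\cosh^2v\,du^2+dv^2$. Coordinate segments are circular arcs, and true distances dominate coordinate distances. Choose $r=r(\delta)$ so that the coordinate squares of half-side $10r$ about $x_1,x_2$ contain neither $x_3$ nor $x_4$. Choose $v_0\in\{0,3r,6r\}$ differing by more than $r$ from both $v(x_3)$ and $v(x_4)$.

The first path has vertices $(0,0),(0,v_0),(l,v_0),(l,0)$. For the second, move from each of $x_3,x_4$ vertically away from the level $v_0$ to the boundary of a very large coordinate rectangle. Join the two endpoints along that boundary. ∎

**Proposition 3.2.** *Let $G\subset\mathcal G$ be finitely generated and let $A>0$. There are constants $C,k$ such that every $g\in G$ admits a sequence of homeomorphisms of $X$*
$$\mathrm{id}=g_0,g_1,\dots,g_m=g,\qquad m\le C|g|,$$
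*with the following property. For every $j<m$ and all closed topological discs $K_1,\dots,K_4\subset X$ of area at least $A$, there are $k$-paths $c,c'$ such that $g_j(c)$ joins $K_1$ to $K_2$, $g_{j+1}(c')$ joins $K_3$ to $K_4$, and*
$$g_j(c)\cap g_{j+1}(c')=\varnothing.$$

The discs need not be disjoint or distinct.

*Proof.* For each element $s$ of a finite symmetric generating set, fix a lifted isotopy $(s^\tau)_{0\le\tau\le1}$ from the identity to $s$. It need not preserve area. Write $g=s_1\cdots s_{|g|}$, and consider the path formed by the maps $s_1\cdots s_{i-1}s_i^\tau$.

Sets of area at least $A$ have diameter bounded below. The maps $s_1\cdots s_{i-1}$ preserve area, and the maps $s^\tau$ are uniformly equicontinuous. Hence there is $\delta>0$, independent of $g$, such that the preimage of such a set under any map on the path has diameter at least $8\delta$.

Take $r$ from Lemma 3.1. Subdivide each generating isotopy finely enough that consecutive maps $g_j,g_{j+1}$ on the path have the property that $e=g_{j+1}^{-1}g_j$ moves every point by less than $r/3$. Then $m\le C|g|$.

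A connected set of diameter at least $8\delta$ cannot be covered by three balls of radius $\delta$. We can therefore choose points $x_i\in g_j^{-1}K_i$ at mutual distances at least $\delta$. Let $c,c''$ be the paths given by Lemma 3.1. Extend $c''$ by short geodesic segments to a path $c'$ from $ex_3$ to $ex_4$. Then $e(c)\cap c'=\varnothing$. Apply $g_{j+1}$. ∎

## 4. Twisting

For a loop $\lambda$ in $\Sigma$ avoiding $y,y'$, let $w(\lambda;y,y')$ be its algebraic intersection number with a path from $y$ to $y'$. This is its winding number in $\Sigma\setminus\{y,y'\}$.

Let $x,y,p,q\in\Sigma$ be distinct periodic points of $h\in\mathcal G$, all fixed by $h^n$. For a path $\eta$ from $x$ to $y$ avoiding $p,q$, put
$$\ell(x,y;p,q)=\tfrac1n\,w(h^n\eta-\eta;p,q).$$
Thus $n\ell$ is the difference of the rotation numbers of $y$ and $x$ under $h^n$ in $\Sigma\setminus\{p,q\}$. It is additive and antisymmetric in each pair. After identifying $\Sigma$ with $\widehat{\mathbb C}$, it is also the degree of the loop in $\mathbb C^*$ traced by the cross-ratio
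$$\frac{(y-p)(x-q)}{(y-q)(x-p)}$$
along an isotopy from the identity to $h^n$. Consequently
$$\ell(x,y;p,q)=\ell(p,q;x,y).\tag{4.1}$$

A *crossing arc* for disjoint closed discs $K,K'\subset X$ has one endpoint in each disc and is otherwise disjoint from them. Fix $G,A,k$ as in Proposition 3.2. Call a crossing arc *$g$-simple* if it lies in the $g$-image of a $k$-path.

**Lemma 4.1.** *Let $g\in G$, and let $K,K'$ be disjoint closed discs of area at least $A$. Let $\lambda$ be a loop formed by an $\mathrm{id}$-simple crossing arc $\alpha$, a $g$-simple crossing arc $\alpha'$, and paths in $K$ and $K'$. Then*
$$|w(\lambda;y,y')|\le C'(|g|+1)$$
*for all $y,y'\notin K\cup K'\cup\alpha\cup\alpha'$, where $C'$ depends only on $G$ and $A$.*

*Proof.* Apply Proposition 3.2 to $K,K',K,K'$. We obtain a sequence of at most $2C|g|+2$ crossing arcs from $\alpha$ to $\alpha'$. Consecutive arcs are either disjoint or both $g_j$-simple for the same $j$. Arcs are nowhere dense, so after a small perturbation $y,y'$ avoid all of them.

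Close up each consecutive pair using arcs in $K$ and $K'$. The winding numbers do not depend on these choices, and they add up to $w(\lambda;y,y')$.

A disjoint pair gives a Jordan curve, which contributes at most $1$ in absolute value. A union of $2k$ circular arcs is a graph whose number of edges is bounded in terms of $k$. So any other pair gives a loop in an embedded graph of bounded size, traversing each edge at most twice. Such a loop is a sum of boundedly many Jordan curves. ∎

**Proposition 4.2.** *Let $h$ be slow, and let $x_1,\dots,x_4\in X$ be distinct fixed points of $h$. Suppose that they have neighbourhoods $B_i$ with*
$$h^n(B_1\cup B_2)\cap(B_3\cup B_4)=\varnothing\qquad\text{for all }n\ge0.$$
*Then $\ell(x_1,x_2;x_3,x_4)=0$.*

*Proof.* We may take the $B_i$ to be small disjoint closed metric balls centred at the $x_i$. Put $g=h^n$ and $K_i=gB_i$ for $i=1,2$. All implied constants are independent of $n$.

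Choose a Möbius coordinate in which $x_3=0$ and $x_4=\infty$. For a path $\beta$ avoiding these points, let $\theta(\beta)$ be its change of argument divided by $2\pi$. For a circular arc, $|\theta|\le1$.

*Claim: every path $\beta$ in $K_1$ or $K_2$ satisfies $\theta(\beta)=O(|g|+1)$.*

The value depends only on the endpoints of $\beta$, and does so continuously. We may therefore take $\beta=g\sigma$, where $\sigma$ is a geodesic segment in $B_i$ with generic endpoints.

Let $\alpha$ be the crossing arc for $B_3,B_4$ contained in a minimizing geodesic $[x_3,x_4]$. This geodesic is a ray in our coordinate, and $\beta$ avoids $B_3\cup B_4$. Hence $|\theta(\beta)|\le|\beta\cdot\alpha|+1$.

Choose another crossing arc for $B_3,B_4$ of the form $\alpha'=g\sigma'$, with $\sigma'$ a geodesic segment. Generically $\sigma$ and $\sigma'$ lie on different circles, so $|\beta\cdot\alpha'|\le2$. Lemma 4.1, with $y,y'$ the endpoints of $\beta$, gives $\beta\cdot\alpha-\beta\cdot\alpha'=O(|g|+1)$. This proves the claim.

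Now fix a circular arc $\eta$ from $x_1$ to $x_2$ avoiding $x_3,x_4$. The path $g\eta$ consists of a path in $K_1$, a $g$-simple crossing arc for $K_1,K_2$, and a path in $K_2$. There is also a circular crossing arc for $K_1,K_2$ avoiding $x_3,x_4$, and it has $|\theta|\le1$. Compare these two crossing arcs by Lemma 4.1 with $(y,y')=(x_3,x_4)$, and use the claim for the paths inside $K_1,K_2$. We get $\theta(g\eta)=O(|g|+1)$. Therefore
$$n\,|\ell(x_1,x_2;x_3,x_4)|=|\theta(h^n\eta)-\theta(\eta)|=O(|h^n|+1)=o(n).\qquad∎$$

## 5. Stretching

**Proposition 5.1.** *Let $h$ be slow. Let $I$ be either*

*(a) a maximal isotopy of $h$ on $\Sigma$, or*

*(b) a maximal isotopy on $S\ne S^2$ whose lift to $X$ ends at $h$.*

*Then no trajectory of $I$ self-crosses.*

*Proof.* Suppose that $\gamma$ self-crosses, with data $t_\pm,R,L,T$. We may take $t_\pm$ to be integers. Put $q=t_+-t_-$ and $F=h^q$. Let $H$ be the $q$-th power of the lift to $P$ determined by $I$. Then $HR\cap L\ne\varnothing$. From now on, restrict $\gamma$ to $[t_-,t_+]$.

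Steps 1 and 2 are a variant of the horseshoe construction in [LT22, §3].

**Step 1: a row of half-planes.** The path $\gamma$ avoids $TR\cup TL$, and $T\gamma$ avoids $R\cup L$. By linking, $\gamma(t)=T\gamma(s)$ for some interior times $s\ne t$. Replacing $T$ by $T^{-1}$ if necessary, assume $s<t$. The paths $T^i\gamma|_{[s,t]}$ concatenate to a properly embedded transverse line $\Lambda$, which $T$ translates forward.

In case (a), let $\pi:P\to\Sigma$ be the covering projection onto $D$. In case (b), let $\pi:P\to X$ be a lift of that projection. By (Q2) and (2.1), $T$ then has trivial image in $\pi_1(S)$. In both cases $\pi$ is a covering onto a proper open subset of $\Sigma$, and
$$\pi T=\pi,\qquad \pi H=F\pi.$$

Put $R_i=T^iR$ and $L_i=T^iL$. We claim that these sets and $\Lambda$ are pairwise disjoint.

- If $\Lambda$ met $L$, a positive ray of $\Lambda$ would lie in both $L$ and $TL$. So $\Lambda$ avoids every $L_i$, and similarly every $R_i$.
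- Brouwer's lemma says that an arc disjoint from its image under a fixed-point-free orientation-preserving plane homeomorphism is disjoint from all its other iterates. Hence the $R_i$ are pairwise disjoint, and so are the $L_i$.
- If $R_i$ met $L_j$, then $\partial R_i\subset L_j$ or $\partial L_j\subset R_i$, because half-planes are unions of leaves. In the first case, the transverse path $T^i\gamma|_{[t_-,s]}$ from $\partial R_i$ to $\Lambda$ would stay in $L_j$, which is impossible. The second case is symmetric.

The family is locally finite, since a flow box meets at most two disjoint half-planes bounded by leaves.

On each side of $\Lambda$, the order at infinity is a $T$-invariant linear order on these half-planes. Each half-plane is joined to $\Lambda$ by a compact arc avoiding the others, contained in a translate of $\gamma$. Distant translates of one such arc are disjoint from any given one. So if $Y,Y'$ are half-planes on the same side, then $T^{-i}Y<Y'<T^iY$ for large $i$. In particular $Y<TY$.

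If $R$ and $L$ were on opposite sides, $\{R,L\}$ and $\{TR,TL\}$ would thus be unlinked. So they are on the same side. After shifting the indices of the $L_i$, the order is
$$\cdots<R_0<L_0<R_1<L_1<\cdots,$$
and $L=L_m$ for some $m$. Linking says that $m\notin\{-1,0\}$.

**Step 2: stretching of paths.** A *bridge* is an arc joining the boundaries of two of these half-planes and otherwise avoiding all of them. Let
$$E_n=\{i: H^nR_0\cap L_i\ne\varnothing\}\qquad(n\ge1).$$
These sets increase with $n$.

The line $H^n\partial R_0$ avoids every $R_i$ and is disjoint from its $T$-translates. It meets $L_i$ for every $i\in E_n$, since $L_i$ contains the set $H^nL_i$, which is disjoint from $H^nR_0$. A bridge from $L_i$ to $L_j$ with $|i-j|\ge2$ would meet its own $T$-translate. Thus $E_n$ is an interval of integers, and:

- if $i-1,i\in E_n$, then $H^n\partial R_0$ contains a bridge from $L_{i-1}$ to $L_i$;
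- symmetrically, if $i-1,i\in E_n$, then $H^{-n}\partial L_l$ contains a bridge from $R_{l-i}$ to $R_{l-i+1}$, for every $l$.

We have $m\in E_1$. If $E_1=\{m\}$, then $HR_0$ would contain a bridge from $R_0$ to $L_m$ disjoint from its $T$-translate, contrary to linking. So $E_1\supset\{j-1,j\}$ for some $j\ne0$.

Suppose that $i-1,i\in E_n$. For $l=i+j-1$ and $l=i+j$, the line $H^{-1}\partial L_l$ contains a bridge joining $R_i$ to one of $R_{i\pm1}$. This bridge meets the bridge in $H^n\partial R_0$ from $L_{i-1}$ to $L_i$. Hence $i+j-1,i+j\in E_{n+1}$. By induction, $E_n$ contains all integers between $j$ and $nj$.

Translating by powers of $T$, we obtain the following.

> **(5.1)** Given $M$, for all large $n$ and every $i$, there are $M$ bridges from $R_i$ to $R_{i+1}$ lying in distinct sets $H^{-n}L_l$, and $M$ bridges from $L_i$ to $L_{i+1}$ lying in distinct sets $H^nR_l$.

A **u-path** is a path in $P$ that avoids all the $R_i$ and meets at least two of the $L_i$. An **s-path** is defined by exchanging $R$ and $L$. They have three properties.

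1. $H$ takes u-paths to u-paths, and $H^{-1}$ takes s-paths to s-paths.
2. Every u-path meets some $T$-translate of every s-path. Indeed, suppose that the u-path meets $L_i$ and $L_j$ with $i<j$. Translate the s-path so that it meets $R_j$ and some $R_l$ with $l>j$. The two pairs are linked.
3. Given $M$, for all large $n$, the $H^n$-image of every u-path meets at least $M$ of the $L_i$, and the $H^{-n}$-image of every s-path meets at least $M$ of the $R_i$. Indeed, the u-path just considered meets every bridge from $R_j$ to $R_{j+1}$, so (5.1) applies. The other case is symmetric.

**Step 3: a disc that forces stretching.** We claim:

> **(5.2)** There are closed discs $B,B'\subset X$ and $n_1\geq1$ such that every path from $B$ to $B'$ has an initial segment with a lift $\beta$ for which $H^{n_1}\beta$ is a u-path or $H^{-n_1}\beta$ is an s-path.

Use (5.1) with $M=4$ to choose $n_1$, bridges $\sigma_1,\dots,\sigma_4$ from $R_0$ to $R_1$, and bridges $\upsilon_1,\dots,\upsilon_4$ from $L_0$ to $L_1$. Each family is pairwise disjoint, and we number it in order.

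Let $V_{ij}$ be the compact disc bounded by $\sigma_i,\sigma_j$ and segments of $\partial R_0,\partial R_1$. Define $W_{ij}$ similarly from the $\upsilon$'s. Half-planes are connected and unbounded, so $V_{14}$ avoids all the $L_i$ and $W_{14}$ avoids all the $R_i$. Therefore $Q=V_{14}\cap W_{14}$ avoids every half-plane.

By linking, the interiors of $V_{23}$ and $W_{23}$ meet. Choose a closed disc $\tilde B$ in their intersection that projects injectively to a disc $B\subset X$. Choose a closed disc $B'\subset X\setminus\pi(Q)$.

Lift a path from $B$ to $B'$, starting in $\tilde B$, until it first meets $\partial V_{14}\cup\partial W_{14}$. This must happen, since $Q$ is compact and the path leaves $\pi(Q)$. The resulting path $\beta$ lies in $Q$ and ends on one of $\sigma_1,\sigma_4,\upsilon_1,\upsilon_4$. It therefore meets two of the $\sigma_i$ or two of the $\upsilon_i$. This proves (5.2).

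**Step 4: a Lipschitz function.** Let $G$ be a finitely generated group in which $|F^n|=o(n)$. Apply Proposition 3.2 with $A$ the smaller of the areas of $B$ and $B'$, obtaining $C$ and $k$.

A *u-arc* is an embedded arc in $\Sigma$ having a lift that is a u-path. Define *s-arcs* similarly. By property 2, every u-arc meets every s-arc.

Let $\mathcal U$ be the set of homeomorphisms $g$ of $X$ such that, for some circular arc $c$, the arc $g(c)$ contains three disjoint u-arcs. Define $\mathcal S$ using s-arcs. Then
$$F\mathcal U\subset\mathcal U,\qquad F^{-1}\mathcal S\subset\mathcal S,\qquad \mathcal U\cap\mathcal S=\varnothing.$$
To check the last assertion, suppose that $g$ lies in both sets. The two circular arcs share nine points, so they lie on one circle. But on a circle, an arc meeting three disjoint arcs contains one of them. The contained u-arc then misses the other two s-arcs, a contradiction.

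By (5.2) and property 3 with $M=6k$, there is $N$ with the following property. Whenever $g$ is a homeomorphism of $X$, $c$ is a $k$-path, and $g(c)$ joins $B$ to $B'$, at least one of these statements holds:

- **(u)** $F^Ng\in\mathcal U$, and $F^Ng(c)$ contains a u-arc;
- **(s)** $F^{-N}g\in\mathcal S$, and $F^{-N}g(c)$ contains an s-arc.

Indeed, one of the at most $k$ pieces of the stretched lift meets six half-planes of the relevant kind. It therefore has three disjoint subarcs, each joining two of them.

Define
$$\kappa(g)=\inf\{n\in\mathbb Z:F^ng\in\mathcal U\}.$$
The number $\kappa(\mathrm{id})$ is finite. To see this, apply $H$ to a u-path and perturb it, obtaining a u-path that lifts a polygonal path in $X$. Property 3 and the same pigeonhole argument give $F^n\in\mathcal U$ for large $n$. Symmetrically, $F^{-n}\in\mathcal S$ for large $n$.

Let $g,g'$ be consecutive terms, in either order, of a sequence from Proposition 3.2. We claim that
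$$\kappa(g')\le\kappa(g)+4N.\tag{5.3}$$
Suppose that $F^ng\in\mathcal U$. All $F$-iterates of $B$ and $B'$ have area at least $A$. Hence there are $k$-paths $c,c'$ with $g(c)\cap g'(c')=\varnothing$ such that both $F^{n+N}g(c)$ and $F^{n+3N}g'(c')$ join $B$ to $B'$.

For the first path, alternative (s) would give $F^ng\in\mathcal S$. So (u) holds, and $F^{n+2N}g(c)$ contains a u-arc. The disjoint set $F^{n+2N}g'(c')$ then contains no s-arc. Thus (u) holds for the second path too, and $F^{n+4N}g'\in\mathcal U$. This proves (5.3).

Apply (5.3) along the sequence for $F^n$. Since $\kappa(F^n)=\kappa(\mathrm{id})-n$, we obtain
$$n\le4NC\,|F^n|.$$
This contradicts slowness. ∎

## 6. Recurrence in the universal cover

**Proposition 6.1.** *A slow element $h$ has no wandering point in $\Sigma$.*

*Proof.* For $S=S^2$ this is Poincaré recurrence. Otherwise, let $f$ be the induced map of $S$, and choose $I$ as in Proposition 5.1(b). For a component $D$ of $\mathrm{dom}(I)$, let $\tilde f:P\to P$ be the lift, and let $\pi:P\to X$ lift the projection to $D$. Step 1 follows [LC05]. The analysis of bands is in the spirit of [LT18, GLP].

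**Step 1: for each leaf $\psi$ and compact $K\subset P$, only finitely many deck transformations $T$ satisfy $T\psi\cap K\neq\varnothing$.**

Let $O$ be a small disc about $y\in P$. Suppose that $z\in O$ and $\tilde f^nz\in TO$ with $n\ge2$. The trajectory of $z$ crosses $\phi_y$ and later $T\phi_y$. Sliding endpoints along leaves gives a transverse path from $y$ to $Ty$, and hence a transverse loop in $D$.

Apply this to the first-return map of $f^2$ on the projection of $O$. The homology classes of the resulting loops define a function $O\to H_1(S;\mathbb Z)$. It is bounded by a constant times the return time, so it is integrable by Kac's lemma. By (2.1) and Birkhoff's theorem, its mean is zero. Thus zero is a convex combination of finitely many of its values, and the coefficients can be taken rational. Concatenating the corresponding loops gives a transverse loop through the projection of $y$ that is null-homologous in $S$.

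The intersection number of a path with this loop depends only on the endpoints of the path. It is bounded, because $S$ is compact and the loop locally consists of finitely many transverse strands. Leaves always cross the loop with the same sign. Hence every parametrized leaf crosses it finitely many times. This proves the assertion for a small flow box about $y$, and compactness gives it for $K$.

**Step 2: a band that typical trajectories leave.**

Suppose that $h$ has a wandering open set in $X$. It contains no fixed point, so it projects into $\mathrm{dom}(I)$. Choose $D,\pi,y,O$ with $\pi(O)$ inside it. By Poincaré recurrence in $S$, there are $n\ge2$ and $T$ for which the open set
$$W=O\cap\tilde f^{-n}(TO)$$
is nonempty. The image of $T$ in $\pi_1(S)$ is nontrivial, since $\pi(O)$ wanders.

Choose a transverse path from $y$ to $Ty$. Perturbing it in flow boxes, arrange that its projection $\Theta$ has $\mu(\Theta)=0$. Its translates form a transverse line $\Lambda$ with $\Lambda(0)=y$ and $T\Lambda(u)=\Lambda(u+1)$. Let $\phi^u$ be the leaf through $\Lambda(u)$, and put $U=\bigcup_u\phi^u$.

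Choose an ergodic component $\nu$ of $\mu$ that gives measure zero to $\Theta$ and positive measure to the projection of $W$. Let $x\in D$ be $\nu$-typical. We claim that the trajectory of each lift $\tilde x$ meets $U$ only during a bounded set of times.

A transverse path between two leaves of $U$ meets only those leaves and the leaves separating them, so it stays in $U$. The set of times is therefore an interval. Suppose that it contains a positive ray. The negative case is symmetric.

Take a small disc $O'$ about $\tilde x$. There are return times $n_j=O(j)$, with gaps at least $2$, and deck transformations $T_j$ such that $\tilde f^{n_j}\tilde x\in T_jO'$. The trajectory crosses the leaves $T_j\phi_{\tilde x}$ at distinct times, so the $T_j$ are distinct. For large $j$ these leaves lie in $U$. Step 1, applied to $\Lambda([0,1])$, shows that
$$T_j=T^{k_j}T_j'$$
with $T'_j$ in a fixed finite set. Hence $\max_{j\le J}|k_j|$ grows at least linearly in $J$. Since $T$ acts on $X$ with positive translation length, this contradicts (2.1). The claim follows.

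**Step 3: all passages go in the same direction.**

Let $\gamma$ be a lifted trajectory of $x$ that meets $U$. Choose $t_-<t_+$ so that all its visits to $U$ occur in $(t_-,t_+)$. The corresponding half-planes $R,L$ are disjoint from $U$, so each lies on one side of $\Lambda$. By Step 1, the set of $u$ for which $\gamma$ meets $\phi^u$ is a bounded open interval $(u_-,u_+)$.

Say that a half-plane disjoint from $U$ has *position* $v$ if it lies to the left of $\phi^u$ for $u<v$ and to the right for $u>v$. Then $R$ has position $u_-$ and $L$ has position $u_+$. The map $T$ adds $1$ to positions. Half-planes with different positions are separated by a leaf. They are therefore disjoint, and on a given side of $\Lambda$ they are ordered by position.

Take $\gamma$ to be a trajectory whose orbit visits $W$. It meets $\phi^0$ and $\phi^1$, so $u_+-u_->1$. If $R$ and $L$ were on the same side, we would have $R<TR<L<TL$. This is a self-crossing, excluded by Proposition 5.1. Hence $\gamma$ passes from one side $P^-$ of $\Lambda$ to the other side $P^+$.

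Suppose that another lift $\gamma'$ of the same trajectory passed from $P^+$ to $P^-$, with half-planes $R',L'$ and interval $(u'_-,u'_+)$. Use common times $t_\pm$ for both lifts. After translating $\gamma'$ by a power of $T$, the two intervals overlap. Then $R<L'$ in $P^-$ and $R'<L$ in $P^+$, so the cyclic order is $R,L',L,R'$. This is again a self-crossing.

Thus all passages go from $P^-$ to $P^+$. By ergodicity, the direction is the same for $\nu$-almost every $x$.

**Step 4: flux.**

Let $\hat f$ and $\hat\nu$ be the lifts of $f$ and $\nu$ to the annulus $P/\langle T\rangle$. Let $\mathbf 1$ be the indicator function of $P^+/\langle T\rangle$, and put $\chi=\mathbf 1\circ\hat f-\mathbf 1$. This bounded function has compact support, because the isotopy lifts and $\Lambda/\langle T\rangle$ is compact.

The sum of $\chi$ over the lifts of a typical point $x$ is, up to a fixed sign, the intersection number $I(x)\cdot\Theta$. At close returns of $x$, the Birkhoff sums of this function are intersection numbers of $\Theta$ with homology classes of size $o(n)$, by (2.1). Thus $\int\chi\,d\hat\nu=0$.

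On the other hand, Steps 2 and 3 show that along almost every orbit $\chi$ is nonzero only finitely often. Its sum is $0$ or $1$, and it equals $1$ on a set of positive measure. Let $Z$ be the set of points at which $\chi$ is nonzero for the first time along their orbit. The iterates of $Z$ are disjoint and cover $\{\chi\ne0\}$ up to a null set. Hence
$$\int\chi\,d\hat\nu=\int_Z\sum_{n\in\mathbb Z}\chi\circ\hat f^n\,d\hat\nu>0,$$
a contradiction. ∎

## 7. Proof of Theorem A

The limit exists by subadditivity. Suppose that it is zero.

We first find a slow lift $h\in\mathcal G$ of $f$. On the sphere, take $h=f$. In genus at least two, the projection $\mathcal G\to\mathrm{Homeo}_0(S,\mu)$ is an isomorphism. On the torus, choose $h$ with a fixed point. A shortest word for $f^n$ lifts to $h^n\tau_n$, where $\tau_n$ is a deck translation. Evaluating at the fixed point shows that $\tau_n$ has size $O(|f^n|)$. Adding a basis of the deck group to the lifted generators makes $h$ slow.

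By (2.1), periodic points of $f$ lift to periodic points of $h$ with the same period. In genus at least two, $f$ has a fixed point by the Lefschetz theorem. So in every case $h$ has at least three fixed points, and in positive genus they accumulate at $\infty$.

In positive genus, (2.1) also shows that $\mu$ has rotation vector zero. Thus (Q4) applies in every case, and $h$ has a periodic point that is not fixed.

By Proposition 6.1, points recurrent in both time directions are dense in $\Sigma$ for every power of $h$. By Proposition 5.1(a), statement (Q3) applies to them.

**Lemma 7.1.** *Let $I$ be a maximal isotopy on $\Sigma$ of a power $F$ of $h$. Let $x\in\mathrm{dom}(I)$ be periodic, and let $\lambda_x$ be the loop traced by $x$ over one period. There is a neighbourhood of $x$ such that, for every bi-recurrent point $w$ whose orbit meets it, $\lambda_x$ is freely homotopic in $\mathrm{dom}(I)$ to a positive power of $\Theta_w$.*

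*Proof.* Write $\tilde F^n\tilde x=T'\tilde x$, where $n$ is the period, and put $\phi=\phi_{\tilde x}$. The trajectory of every point near $\tilde x$ crosses $\phi$ and later $T'\phi$. So some lift $\Lambda$ of $\Theta_w$ does the same.

A leaf meets the transverse Jordan curve $\Theta_w$ at most once. Since $\phi$ meets both $\Lambda$ and $T'^{-1}\Lambda$, these two lifts coincide. Thus $T'$ is a power of the generator of the stabilizer of $\Lambda$. The order of the two crossings makes the power positive. ∎

Call two periodic points *separated* if they have neighbourhoods $O,O'$ such that, for some positive power $F$ of $h$, we have $F^nO\cap O'=\varnothing$ for all $n\in\mathbb Z$.

**Lemma 7.2.** *If $\ell(x,y;p,q)\ne0$, then $x$ and $y$ are separated.*

*Proof.* By the Poincaré–Birkhoff property, there is a periodic point $z$ whose rotation number in $\Sigma\setminus\{p,q\}$ lies strictly between those of $x$ and $y$. Let $F$ be a power of $h$ fixing all five points. Normalizing an isotopy by Möbius transformations and applying (Q1), choose a maximal isotopy of $F$ fixing $p,q,z$.

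The loops $\lambda_x$ and $\lambda_y$ have nonzero winding numbers of opposite signs about $(p,q)$. In particular, $x,y$ lie in the domain of the isotopy. If they were not separated, a single bi-recurrent orbit would visit both neighbourhoods given by Lemma 7.1. The two loops would then be homotopic to positive powers of one loop, which is impossible. ∎

Now choose a maximal isotopy $I$ of $h$ on $\Sigma$ with at least three fixed points. Let $x$ be periodic and not fixed. The Jordan curve $\Theta_x$ is transverse, so it is not contractible in $\mathrm{dom}(I)$. It therefore separates two points $p,q\in\mathrm{Fix}(I)$. For a third point $r\in\mathrm{Fix}(I)$, Lemma 7.1 gives
$$\ell(r,x;p,q)\ne0.$$
If $p$ or $q$ is the added point $\infty$, replace it by a nearby fixed point in $X$. This does not change the winding number defining $\ell$.

By the Poincaré–Birkhoff property, there is an infinite set $Y\subset X\setminus\{p,q\}$ of periodic points with pairwise distinct rotation numbers about $(p,q)$. By Lemma 7.2 they are pairwise separated.

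If $p$ is separated from every point of $Y$, put $p'=p$. Otherwise, let $p'\in Y$ be a point not separated from $p$. Define $q'$ in the same way. Choose distinct $y,z\in Y\setminus\{p',q'\}$. Lemma 7.2 and (4.1) give
$$\ell(y,z;p',p)=\ell(y,z;q,q')=0,$$
where a term with equal last entries is zero. By additivity,
$$\ell(y,z;p',q')=\ell(y,z;p,q)\ne0.$$
In particular $p'\ne q'$. But each of $y,z$ is separated from each of $p',q'$. This contradicts Proposition 4.2, applied to a suitable power of $h$. Theorem A is proved. ∎

## 8. Proof of Theorem B

On the sphere, we must also deal with maps that have only two periodic points.

**Lemma 8.1.** *Let $u,t\in\mathrm{Homeo}_0(S^2,\mu)$. Suppose that $u$ is slow and commutes with both $tut^{-1}$ and $v=t^2ut^{-2}$. Then $vu^{-1}$ has finite order.*

*Proof.* Suppose that $w=vu^{-1}$ has infinite order. Then so does $u$. Also $w$ is slow, since $w^n=t^2u^nt^{-2}u^{-n}$.

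By the theorems of Lefschetz and Brouwer, $u$ has at least two fixed points $p,q$. By Theorem A, it has no other periodic point. The map $tut^{-1}$ commutes with $u$, so it preserves $\{p,q\}$. Its only periodic points are $tp,tq$. Hence $t$ preserves $\{p,q\}$, and $t^2,v,w$ fix both points. By Theorem A, none of $u,v,w$ has a periodic point in the annulus $S^2\setminus\{p,q\}$.

For a lift $\tilde g$ of one of these three maps, let $\rho(\tilde g)$ be its irrational rotation number from (Q6). Let $\Delta_{\tilde g}$ be its horizontal displacement, viewed as a function on the annulus. We claim that
$$\Delta_{\tilde g^n}/n\longrightarrow\rho(\tilde g)\quad\text{in measure, along }n=j!.\tag{8.1}$$

Let $a/b<\rho(\tilde g)$, with $b>0$. By (Q5), there is a line joining the ends whose lifts $\lambda_i$ satisfy that $\tilde g^b\lambda_i$ lies to the right of $\lambda_{i+a}$. The other side is excluded by the value of $\rho$. If $b$ divides $n$ and both $x$ and $g^nx$ lie in a compact set $K$, it follows that
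$$\Delta_{\tilde g^n}(x)\ge na/b-C_K.$$
Since $g$ preserves area, taking $K$ large makes the exceptional set uniformly small. The upper bound is symmetric. This proves (8.1).

The number $\rho$ is invariant under conjugation by lifts of area- and orientation-preserving maps fixing $p,q$, as also follows from (8.1). Choose a lift $\tilde u$, and let $\tilde v$ be its conjugate by a lift of $t^2$. Then $\rho(\tilde v)=\rho(\tilde u)$. Moreover, $\tilde v\tilde u\tilde v^{-1}$ is a lift of $u$ with the same rotation number as $\tilde u$, so it equals $\tilde u$.

For $\tilde w=\tilde v\tilde u^{-1}$ we therefore have
$$\Delta_{\tilde w^n}\circ u^n=\Delta_{\tilde v^n}-\Delta_{\tilde u^n}.$$
By (8.1), $\rho(\tilde w)=0$. This contradicts irrationality. ∎

*Proof of Theorem B.* Doubling and passing to the orientation cover if necessary, we may assume that the surface is closed and oriented. By the Oxtoby–Ulam theorem [OU], after conjugation and rescaling the measure is area.

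By Margulis's normal subgroup theorem [Ma], every normal subgroup of $\Gamma$ is finite or has finite index. It therefore suffices to find an element of infinite order whose image has finite order. We may pass freely to finite-index subgroups, all of which have finite abelianization.

The image of $\Gamma$ in the mapping class group is finite. In genus at least two this is the theorem of Farb–Masur [FM]. For the torus it holds because $\mathrm{GL}_2(\mathbb Z)$ is virtually free. Thus we may assume that $\Gamma$ maps into $\mathrm{Homeo}_0(S,\mu)$.

By Chernousov–Lifschitz–Morris [CLM], in the form stated in [LiM, Theorem 8.1], $\Gamma$ contains a copy of one of the following groups:

1. a non-uniform lattice in $\mathrm{SL}_3(\mathbb R)$ or $\mathrm{SL}_3(\mathbb C)$;
2. a finite-index subgroup of $\mathrm{SL}_2(\mathcal O)$, where $\mathcal O$ is the ring of integers of a number field and has infinitely many units.

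In case 1 the lattice is arithmetic, and isotropic forms of $\mathrm{SL}_3$ are quasi-split. So it meets a maximal unipotent subgroup in a lattice, which is torsion-free, nonabelian and two-step nilpotent. Choose noncommuting elements $u,t$ there. In case 2, choose a nontrivial upper triangular unipotent $u$ and a diagonal element $t$ of infinite order.

In both cases $u$ commutes with all its conjugates by powers of $t$, and $t^2ut^{-2}u^{-1}$ has infinite order. By Lubotzky–Mozes–Raghunathan [LMR], a unipotent element of an irreducible higher-rank lattice satisfies $|u^n|=O(\log n)$.

If $S$ has genus at least two, Theorem A shows that $u$ acts trivially.

If $S$ is the torus, the mean rotation vector is a homomorphism $\Gamma\to\mathbb R^2/\mathbb Z^2$, so it has finite image. By (Q4), some power of $u$ has a fixed point. By Theorem A, that power acts trivially.

If $S$ is the sphere, Lemma 8.1 shows that $t^2ut^{-2}u^{-1}$ acts with finite order. ∎
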